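# Robustly Learning Mixtures of Arbitrary Product Distributions with Nearly Optimal Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well a mixture of $k$ discrete product distributions can be learned when an adversary replaces an $\varepsilon$-fraction of the samples. Diakonikolas, Kamath, Kane, Li, Moitra and Stewart (2016) obtained total variation error $O(\varepsilon^{1/6})$ for two balanced components. They asked whether the error can be made nearly linear, and whether balancedness can be dropped.

We answer both questions, for any number of components. For every fixed $k$ and alphabet size, our algorithm runs in polynomial time and outputs a mixture of $k$ products with error $\mathrm{poly}(k)\cdot\varepsilon\log^2(1/\varepsilon)$. It assumes nothing about the components or their weights. The power of the logarithm is optimal: under the sparse LPN assumption, already for $k=2$, no polynomial-time algorithm improves on this error by more than a factor of order $(\log\log(1/\varepsilon))^2$.

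## 1 Introduction

### 1.1 Background

A mixture of product distributions describes discrete attributes that are independent given a hidden class. It is the discrete counterpart of a Gaussian mixture, and is also known as the latent class or naive Bayes model. From clean samples, it can be learned in polynomial time for any constant number of classes [FM99, FOS08].

The first efficient estimators that tolerate adversarial corruptions in high dimensions appeared in [DKK+16, LRV16]. Of the families treated in [DKK+16], mixtures of products received the weakest guarantee. That algorithm handles two components, requires every marginal to be bounded away from $0$ and $1$, and has error $O(\varepsilon^{1/6})$. Its authors left the following open for $k=2$.

**Question 1.1.** *Given $\varepsilon$-corrupted samples from an arbitrary mixture of $k$ product distributions, can we efficiently find a mixture whose total variation error is independent of the dimension and nearly linear in $\varepsilon$?*

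Nearly linear error for a single product was obtained only recently [ADKL25]. For three components, or for two unbalanced ones, we know of no earlier polynomial-time algorithm with dimension-independent error.

### 1.2 Our Techniques

We measure parameters against linear tests with bounded coefficients and bounded variance under a reference product, as in [ADKL25]. Such tests have exponential tails even when some symbols are very rare. There are three further ingredients.

The first is a filter that isolates all components near the reference. The second moment matrix of these components is a rank-$k$ signal plus an unknown block-diagonal term, and outliers can hide behind either one. We maintain a low-rank estimate of the signal and use it to fill in the diagonal. Outside a few coordinates, the diagonal of a low-rank matrix is much smaller than its off-diagonal part. As a result, each round either exposes outliers, halves the residual, or shows that the remaining outliers are harmless.

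This produces candidate components with error about $\sqrt\varepsilon$. The second ingredient is a convex program that corrects them jointly, so that the *mixture* has error about $\varepsilon$. We prove that the coordinates split into $O(k^3)$ intervals, each of which is a single coordinate or is redundant given the others. It then suffices to match, on each interval, $k$ means weighted by bounded functions of the other coordinates. Only linear and quadratic statistics need to be protected from outliers, which is why the power of the logarithm does not grow with $k$.

The third ingredient gives the lower bound. A sample from a very unbalanced product is a short list of coordinates, and so is a sparse linear equation. Rejection sampling turns noisy equations into corrupted samples.

### 1.3 Our Results

**Theorem 1.2.** *Let $P$ be any mixture of $k$ product distributions on $[q]^d$, and let $\varepsilon,\tau\in(0,1/2)$. There is an algorithm that takes an $\varepsilon$-corrupted set of $N=\mathrm{poly}(k,d,q,1/\varepsilon)\log(1/\tau)$ samples from $P$, runs in time $N^{\mathrm{poly}(k,q)}$, and outputs a mixture $\widehat P$ of $k$ product distributions such that, with probability at least $1-\tau$,*
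$$d_{\rm TV}(P,\widehat P)\le \mathrm{poly}(k)\cdot\varepsilon\log^2(1/\varepsilon).$$

Without a time limit, error $O(\varepsilon)$ is achievable from polynomially many samples [DL01]. Our second theorem shows that efficient algorithms must lose the logarithmic factors.

**Assumption 1.3 (sparse LPN).** *For every $C$ there is an $m\ge3$ such that the following holds for every fixed prime $p$. No $\mathrm{poly}(n)$-time algorithm distinguishes, with advantage $1/2$, between $n^C$ independent pairs $(a,\langle a,s\rangle+e)$ and $n^C$ independent pairs $(a,\text{uniform})$. Here the common secret $s\in\mathbb F_p^n$ is uniform, $a$ is uniform among vectors with $m$ nonzero entries, and $e$ is zero with probability $1/2$ and uniform otherwise.*

This assumption goes back to [Fei02, Ale03]; see [DIJL23, BBTV24] for general fields. It is believed that any $m>2C$ works.

**Theorem 1.4.** *Suppose Assumption 1.3 holds, and let $k\in\{1,2\}$. For every $C$ there is a $c>0$ such that the following holds for every sufficiently small constant $\varepsilon$. No algorithm using $O(d^C)$ $\varepsilon$-corrupted samples and $\mathrm{poly}(d)$ time learns all mixtures of $k$ products on $\{0,1\}^d$, with probability $2/3$, to error*
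$$c\,\varepsilon\left(\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\right)^{k}.$$
*This holds even if the output may be any distribution with an efficiently computable mass function.*

Under the assumption, the best polynomial-time error is therefore $\varepsilon\log^{2-o(1)}(1/\varepsilon)$ for every fixed $k\ge2$. A single binary product can be learned to error $O(\varepsilon\log(1/\varepsilon))$ [ADKL25]. So the second component costs one more logarithm, and further components cost none.

### 1.4 Discussion and Related Work

The closest works are [DKK+16] and [ADKL25]. The latter also proves the case $k=1$ of Theorem 1.4 for statistical query algorithms. Our construction uses moment matching, in the manner of [DKS17]. Super-polynomial dependence on $k$ in the running time is expected even without corruptions [FOS08, CM19].

For Gaussian mixtures, error $\varepsilon^{\Omega_k(1)}$ was obtained in [LM21, BDJ+22]. Liu and Moitra [LM22] reached nearly linear error with an improper hypothesis, under conditions on the weights and variances. We borrow their plan of correcting rough components by a linear step.

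Several tools have precedents. Filtering, and the use of a second eigenvalue to tell outliers from signal, come from [DKK+16]. Semidefinite relaxations of bounded linear tests were used for corrupted batches in [CLM20, JO20]. Section 5 adapts the multifilter of [DKS18]. Iteratively filling in a diagonal resembles heteroskedastic PCA [ZCW22], and Lemma 2.4 is a variant of the barycentric spanners of [AK08]. Lemma 7.1 is a total variation form of the fact that low-order marginals identify a mixture [CM19].

We leave open the $(\log\log(1/\varepsilon))^2$ gap and a running time polynomial in $q$. We have not optimized the polynomials in $k$.

### 1.5 Organization

Section 2 collects preliminaries, and Section 3 explains where simpler approaches stop. Section 4 derives Theorem 1.2 from three propositions, which are proved in Sections 5–7. Section 8 proves Theorem 1.4.

## 2 Preliminaries

### 2.1 Basic Notation

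We encode a point of $[q]^d$ as $x\in\{0,1\}^{d\times q}$, where $x_{la}=1$ when coordinate $l$ equals $a$. We treat such arrays as vectors. For $u\in\mathbb R^{d\times q}$, we write $u_l$ for row $l$, and $u_I$ for $u$ with the rows outside $I$ set to zero. The products $u^2$ and $u\circ u'$ are entrywise. Let $\Theta$ be the set of arrays whose rows are probability vectors, and let $P_p$ be the product distribution with mean $p\in\Theta$. The target is $P=\sum_j\alpha_jP_j$, where $P_j=P_{p_j}$.

For a signed measure $f$, let $f_I$ be its marginal on $I$, and $f_{-l}$ its marginal on $[d]\setminus\{l\}$. For a symmetric $dq\times dq$ matrix $A$, let $A[v]=v^TAv$. The matrix $\mathrm{diag}(A)$ keeps the $d$ diagonal $q\times q$ blocks, and $\mathrm{off}(A)=A-\mathrm{diag}(A)$.

We may assume that $\varepsilon$ is below a small universal constant. By appending constant coordinates, we may assume $d>k$. Set
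$$L=\ln(1/\varepsilon),\qquad \rho=C_1k^7L,\qquad \xi=(\varepsilon/kdq)^{C_2},$$
where $C_1$ and then $C_2$ are large universal constants. Constants hidden in $O(\cdot)$ do not depend on them.

To *guess* a quantity means to run the rest of the algorithm for each of its possible values, abandoning any branch in which a step cannot be carried out. As usual, we ignore numerical precision in convex programming.

### 2.2 The Adversary and Good Samples

Let $S$ be a set of $N$ independent samples from $P$. The adversary inspects $S$ and replaces at most $\varepsilon N$ points, which gives the input $S'$. Let $S_j\subseteq S$ be the points drawn from $P_j$, and let $S_J=\bigcup_{j\in J}S_j$. Sample points are regarded as distinct objects, so inserted points belong to no $S_j$. For a set $U$ of sample points, write
$$\mu(U)=|U|/N,\qquad \int_U h=\frac1N\sum_{x\in U}h(x),\qquad w_j=\mu(S_j).$$

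A *test set* is an intersection of two sets of the form $\{x:\sum_{i\le 2k}c_iP_{u_i}(x)>0\}$. Every halfspace has this form, since $e^{\langle v,x\rangle}$ is proportional to a product distribution.

**Definition 2.1.** The sample $S$ is *good* if $\sum_j|w_j-\alpha_j|\le\varepsilon$ and $|\mu(S_j\cap H)-w_jP_j(H)|\le\xi$ for all $j$ and all test sets $H$.

Membership in a test set is decided by two polynomial inequalities of degree $d+1$ in $O(kdq)$ parameters. Test sets therefore have VC dimension $O(kdq\log d)$ [GJ95]. By the VC inequality [DL01], $S$ is good with probability $1-\tau/2$. We assume this through Section 7.

### 2.3 Bounds on TV Distance

For $r\in\Theta$ and $s\ge1$, define
$$K(r,s)=\{v:\|v\|_\infty\le1,\ \langle v^2,r\rangle\le s\},\qquad \|u\|_{r,s}=\max_{v\in K(r,s)}\langle v,u\rangle.$$
When $r$ is clear, we write $K=K(r,\rho)$, $\|u\|=\|u\|_{r,\rho}$ and $\mathcal B=\{p\in\Theta:\|p-r\|\le\rho\}$.

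The set $K$ is closed under shrinking entries and changing their signs. So $\|u\|$ is monotone in the numbers $|u_{la}|$, and $v\in K$ implies $v^2\in K$. For $v\in K$ and $X\sim P_p$, the variance of $\langle v,X\rangle$ is at most $\langle v^2,p\rangle\le\rho+\|p-r\|$. Bernstein's inequality gives
$$\Pr\big[|\langle v,X-p\rangle|>t\big]\le2\exp\left(-\frac{t^2}{2(\rho+\|p-r\|+t)}\right).\tag{1}$$

If every row of $u$ sums to zero, define the linear operator $\partial_uf=\sum_lu_l\otimes f_{-l}$, where $u_l$ is viewed as a signed measure on coordinate $l$. Then $\frac{d}{dt}P_{p+tu}=\partial_uP_{p+tu}$. The next three lemmas are proved in Appendix A.

**Lemma 2.2.** *If $p,p'\in\mathcal B$ and $u=p'-p$, then $\|P_{p'}-P_p\|_1\le4\|u\|$ and $\|P_{p'}-P_p-\partial_uP_p\|_1\le16\|u\|^2$.*

### 2.4 Quadratic Forms and Bases

For $K=K(r,s)$, let $\|A\|_K=\max_{v\in K}|A[v]|$. Averaging over random signs of the rows of $v$ shows that $\|\mathrm{diag}(A)\|_K\le\|A\|_K$, so $\|\mathrm{off}(A)\|_K\le2\|A\|_K$. We use the efficiently computable relaxation
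$$\|A\|_{\rm sdp}=\max\Big\{|\langle A,X\rangle|:X\succeq0,\ X_{ii}\le1,\ \sum_ir_iX_{ii}\le s\Big\}.$$

**Lemma 2.3.**

- *(a) $\|A\|_K\le\|A\|_{\rm sdp}\le4\|A\|_K$.*
- *(b) If $\theta>\|A\|_{\rm sdp}$, there is a diagonal matrix $D\succ0$ with $\pm A\preceq D$ and $\|D\|_K\le2\theta$.*
- *(c) If $A\succeq0$, a vector $v\in K$ with $A[v]\ge\|A\|_K/2$ can be found in randomized polynomial time.*

**Lemma 2.4.** *Given $Z\succeq\xi I$, we can efficiently find linearly independent $v_1,\dots,v_{k+1}\in K$ with the following property. In the inner product given by $Z$, let $\lambda$ be the least squared distance from some $v_i$ to the span of the others. Then every $v\in K$ can be written as $\sum_ic_iv_i+v^\perp$, where $v^\perp$ is $Z$-orthogonal to all the $v_i$, $|c_i|\le2$, and $Z[v^\perp]\le4\lambda$.*

**Fact 2.5.** *Every compact set $\mathcal P\subseteq\mathbb R^k$ contains a basis of its span in which all members of $\mathcal P$ have coefficients in $[-1,1]$.*

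To see this, take a basis of largest determinant and apply Cramer's rule.

## 3 Some Natural Approaches, and Where They Stop

**Estimating each component.** By Lemma 2.2, the mixture $\frac12(P_{r+u}+P_{r-u})$ is within $O(\|u\|^2)$ of $P_r$. So the data cannot determine individual components to better than about $\sqrt\varepsilon$. Their errors have to cancel.

**Rescaling to a Euclidean norm.** After standardizing the coordinates, a unit vector can give a rare symbol the coefficient $r_{la}^{-1/2}$. The resulting test has heavy tails. This is the source of the square root in the bound of [DKK+16] for one unbalanced product.

**Zeroing the diagonal.** Suppose two components differ by $n^{-1/2}$ in each of $n$ balanced coordinates. Zeroing the diagonal changes the rank-one signal by about $1/n$ in spectral norm. For $n=\varepsilon^{-1/2}$ this is far more than $\varepsilon$, and there are too many such coordinates for exhaustive search.

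## 4 The Full Algorithm

The algorithm learns one cluster of components at a time, using three subroutines. Each runs in time $N^{\mathrm{poly}(k,q)}$, counting all its guesses. The first finds a reference point.

**Proposition 4.1.** *Let $W\subseteq S'$ and $w=w_j\ge\varepsilon$ satisfy $\mu(W)\le2kw$ and $\mu(W\cap S_j)\ge0.9w$. For some choice of its guesses, Find-Reference$(W,w)$ returns $r\in\Theta$ with $\|p_j-r\|_{r,\rho}\le\rho/2$.*

Given $r$, let $\Delta_j=\|p_j-r\|$ and $g=\rho/(4k+4)$. Consider the $k+1$ thresholds $t_0=\rho/2+(2i-1)g$, for $i\in[k+1]$. Call $t_0$ *admissible* if no $\Delta_j$ lies in $(t_0-g,t_0+g)$. At least one threshold is admissible. Its *cluster* is $G=\{j:\Delta_j<t_0\}$, and $p_j\in\mathcal B$ for all $j\in G$.

**Proposition 4.2.** *If $t_0$ is admissible for $r$, then Isolate$(S',r,t_0)$ returns a set $T\subseteq S'$ and a list $\mathcal Y$ of vectors such that:*

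1. *$\mu(T\triangle S_G)=O(k^6\varepsilon)$.*
2. *For all $V\subseteq T\cup S_G$ and $v\in K$, we have $\int_V\langle v,x-r\rangle^2\le\rho^2\mu(V)+O(k^8\rho^2\varepsilon)$.*
3. *For each $j\in G$, some $y_j\in\mathcal Y$ has $\|\sqrt{w_j}(p_j-r)-y_j\|^2=O(k^8\rho^2\varepsilon)$.*

**Proposition 4.3.** *Let $J\subseteq[k]$, $T\subseteq S'$ and $\gamma\ge\rho^2\varepsilon$. Suppose that $\mu(T\triangle S_J)\le\gamma$, and that $\int_{T\triangle S_J}\langle v,x-r\rangle^2\le\gamma$ for all $v\in K$. Suppose also that $p_j\in\mathcal B$ and $\|\sqrt{w_j}(p_j-r)-y_j\|^2\le\gamma$ for $j\in J$. Given $T,r,\gamma$ and $(w_j,y_j)_{j\in J}$, for some choice of its guesses, Fit returns $p_j'\in\Theta$ with*
$$\Big\|\sum_{j\in J}w_j(P_{p_j'}-P_j)\Big\|_1=O(k^9\gamma).$$

Let $\eta$ be a large universal constant times $k^7\varepsilon$, and let $\gamma$ be a larger one times $k^8\rho^2\varepsilon$.

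> **Algorithm 1: Learn-Mixture**
>
> 1. Guess $w_1,\dots,w_k$, which are multiples of $1/N$. Set $W=S'$ and $J=[k]$.
> 2. While some $j\in J$ has $w_j\ge10\eta$:
>    - Let $r$ be the output of Find-Reference$(W,\max_{j\in J}w_j)$.
>    - Guess $t_0$ and its cluster $G$, with $G\cap J\neq\emptyset$.
>    - Let $(T,\mathcal Y)$ be the output of Isolate$(S',r,t_0)$.
>    - Guess $y_j\in\mathcal Y$ for $j\in G\cap J$. Run Fit on $T\cap W$ to obtain $p_j'$ for these $j$.
>    - Set $W\leftarrow W\setminus T$ and $J\leftarrow J\setminus G$.
> 3. Choose the remaining $p_j'$ arbitrarily, and record the candidate $\sum_jw_jP_{p_j'}$.
> 4. Return the minimum distance estimate among all recorded candidates.

*Proof of Theorem 1.2.* Follow the branch in which all guesses are right. There are at most $k$ rounds. Initially $\mu(W\triangle S_J)\le2\varepsilon$, and each round adds at most $\mu(T\triangle S_G)=O(k^6\varepsilon)$. These errors only add up, because Isolate always starts from $S'$. Hence $\mu(W\triangle S_J)\le\eta$ throughout.

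Proposition 4.1 therefore applies to the heaviest component in $J$, and that component lies in $G$. The set $(T\cap W)\triangle S_{G\cap J}$ is contained in $T\cup S_G$ and has mass at most $2\eta$. So Proposition 4.2 supplies the hypotheses of Proposition 4.3. The components left at the end have total weight at most $10k\eta$. Thus some candidate is within $O(k^{10}\gamma)=\mathrm{poly}(k)\,\varepsilon L^2$ of $P$.

For any two candidates $Q,Q'$, the set $H=\{x:Q(x)>Q'(x)\}$ is a test set, so $|\mu(S'\cap H)-P(H)|\le3\varepsilon$. Step 4 returns the candidate $Q$ minimizing $\max_H|Q(H)-\mu(S'\cap H)|$ over these sets, with $Q(H)$ estimated to within $\varepsilon$ by sampling. Its error is at most three times that of the best candidate, plus $O(\varepsilon)$ [DL01]. There are $N^{\mathrm{poly}(k,q)}$ candidates. By repetition, all randomized steps succeed with probability $1-\tau/2$. ∎

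## 5 Finding a Reference Point, via Filters

In this section we prove Proposition 4.1. Let $\Lambda=25k$. The algorithm maintains a measure $R$ on $W$, which initially gives each point mass $1/N$.

> **Algorithm 2: Find-Reference$(W,w)$.** Repeat:
>
> 1. Let $r$ be the mean of the normalized $R$. Find $v\in K(r,1)$ that maximizes $\int\langle v,x-r\rangle^2dR$ within a factor of $2$.
> 2. If this integral is at most $64k\Lambda^2w$, return $r$.
> 3. Let $h(x)=\langle v,x\rangle$. Let $a$ be least with $R(h\le a)\ge w/4$, and let $b$ be greatest with $R(h\ge b)\ge w/4$.
> 4. If $b-a>2\Lambda$, guess one of the sets $\{h\le a\}$ and $\{h\ge b\}$, and delete it.
> 5. Otherwise let $s(x)=\mathrm{dist}(h(x),[a,b])^2$. Multiply each mass by $1-s(x)/\max s$, where the maximum is over the support of $R$.

Every iteration removes a point. Step 4 occurs at most $8k$ times, so there are at most $2^{8k}$ branches. Write $p=p_j$, and let $R_j$ be the restriction of $R$ to $S_j$. We show that, on some branch, $R_j$ always has mass at least $w/2$.

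**Claim 5.1.** *While $R_j$ has mass at least $w/2$, every $v\in K(r,1)$ satisfies $\int\langle v,x-p\rangle^2dR_j\le12kw$.*

*Proof.* Let $V=\langle v^2,p\rangle$. By goodness, $\int\langle u,x-p\rangle^2dR_j\le w(V+1)$ for both $u=v$ and $u=v^2$. Let $y$ be the mean of the normalized $R_j$. Then $y\le4kr$ entrywise, so $\langle v^2,y\rangle\le4k$. Jensen's inequality gives $\langle v^2,y-p\rangle^2\le2(V+1)$. Hence $V\le4k+\sqrt{2(V+1)}$, which implies $V+1\le12k$. ∎

*Proof of Proposition 4.1.* In Step 4, one of the two sets is at distance at least $\Lambda$ from $h(p)$. Deleting it costs $R_j$ at most $12kw/\Lambda^2$. Over all such steps, the cost is less than $0.2w$.

In Step 5, more than $w/4$ of the mass of $R_j$ has $h(x)$ within $\Lambda$ of $h(p)$. So $h(p)$ is within $\Lambda$ of $[a,b]$, and
$$\int s\,dR_j\le2\Lambda^2w+24kw\le3\Lambda^2w.$$
On the other hand,
$$64k\Lambda^2w<\int\Big(h-\frac{a+b}2\Big)^2dR\le2\int s\,dR+4k\Lambda^2w,$$
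so $\int s\,dR\ge30k\Lambda^2w$. Thus $R_j$ bears at most a $1/(10k)$ fraction of the removed mass, which is at most $0.2w$ in total. By induction, its mass stays at least $0.9w-0.4w=w/2$.

When the algorithm returns, every $v\in K(r,1)$ satisfies
$$\frac w2\langle v,p-r\rangle^2\le2\int\langle v,x-r\rangle^2dR+2\int\langle v,x-p\rangle^2dR_j=O(k^3w).$$
Since $K(r,\rho)\subseteq\sqrt\rho\,K(r,1)$, we get $\|p-r\|_{r,\rho}=O(\sqrt{k^3\rho})\le\rho/2$. ∎

## 6 Isolating a Cluster, via Filters

In this section we prove Proposition 4.2. Let $\Sigma(U)=\int_U(x-r)(x-r)^T$, and let $\beta=c_0/k^2$ for a small universal constant $c_0$.

The algorithm maintains a set $T\subseteq S'$ and a matrix $A$ of rank at most $k+1$. The *residual* of $A$ is $\theta(A)=\|\mathrm{off}(\Sigma(T)-A)\|_{\rm sdp}$. A vector $v\in K$ *fails* if, for some $t\ge t_0$,
$$\mu\{x\in T:|\langle v,x-r\rangle|>t\}>\varepsilon/t^3.\tag{2}$$

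> **Algorithm 3: Isolate$(S',r,t_0)$.** Set $T=S'$ and $A=0$. Repeat:
>
> 1. Enumerate every way of replacing at most $18k/\beta$ blocks of $\mathrm{diag}(A)$ by symmetric blocks with entries in $[-1,1]\cap\xi\mathbb Z$. For each resulting block-diagonal matrix $\widetilde D$:
>    - Let $Z$ be $\xi I$ plus a PSD matrix nearest to $\mathrm{off}(\Sigma(T))+\widetilde D$ in $\|\cdot\|_{\rm sdp}$.
>    - Compute $v_1,\dots,v_{k+1}$ by Lemma 2.4.
>    - Define $A'$ by $A'[v]=Z[v-v^\perp]$, and write $A'=YY^T$, where $Y$ has $k+1$ columns.
>    - For each $z$ in a $\xi$-net of the unit ball of $\mathbb R^{k+1}$, put $y=Yz$ in this round's list $\mathcal Y$. Compute $v_y\in K$ with $\langle v_y,y\rangle=\|y\|$.
> 2. If any of the vectors $v_i$ or $v_y$ fails, remove from $T$ one set witnessing (2), and reset $A=0$.
> 3. Otherwise, if $\theta(A)>\varepsilon$ and some $A'$ has $\theta(A')\le\theta(A)/2$, set $A\leftarrow A'$.
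> 4. Otherwise, return $T$ and $\mathcal Y$.

Step 2 occurs at most $N$ times, with $O(\log(dq/\varepsilon))$ occurrences of Step 3 between consecutive ones. This gives the stated running time.

### 6.1 Setup and Basic Structural Lemmas

**Lemma 6.1.** *At all times $\mu(S_G\setminus T)\le2\varepsilon$. Moreover, let $v\in K$, and suppose either that $U\subseteq S_G$, or that $U\subseteq T$ and $v$ does not fail. Then $\Sigma(U)[v]\le\rho^2\mu(U)+\varepsilon$.*

*Proof.* Let $j\in G$ and $t\ge t_0$. If $|\langle v,x-r\rangle|>t$, then $|\langle v,x-p_j\rangle|>t-t_0+g\ge t/(8k)$. By (1), this has probability at most $2e^{-t/(640k^2)}$ under $P_j$, and it is impossible for $t>2d$. By goodness and the choice of $\rho$ and $\xi$,
$$\mu\{x\in S_G:|\langle v,x-r\rangle|>t\}\le\varepsilon^2/t^3.$$
So at most an $\varepsilon$-fraction of each removed set lies in $S_G$. Adding the adversary's deletions gives the first claim. In both cases of the second claim,
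$$\Sigma(U)[v]\le t_0^2\mu(U)+\int_{t_0}^\infty2t\cdot\varepsilon t^{-3}\,dt\le\rho^2\mu(U)+\varepsilon.\qquad∎$$

The next lemma is the reason that filling in the diagonal makes progress.

**Lemma 6.2.** *Let $B$ be symmetric of rank at most $n$, and let $\theta>\|\mathrm{off}(B)\|_{\rm sdp}$. After at most $6n/\beta$ of its blocks are set to zero, $\mathrm{diag}(B)$ has $\|\cdot\|_K$-norm at most $\beta\theta$.*

*Proof.* Take $D$ from Lemma 2.3(b) for $\mathrm{off}(B)$, and let $\widetilde B=D^{-1/2}BD^{-1/2}$. Then $\mathrm{off}(\widetilde B)$ has spectral norm at most $1$.

If $n+1$ diagonal blocks of $\widetilde B$ had an eigenvalue above $1$, then $\widetilde B$ would be positive definite on the span of the corresponding eigenvectors. This contradicts its rank. The same argument applies to eigenvalues below $-1$. Discard these at most $2n$ blocks.

The remaining principal submatrix has spectral norm at most $2$ and rank at most $n$, so its trace norm is at most $2n$. The spectral norms of its diagonal blocks therefore sum to at most $2n$, and at most $4n/\beta$ of them exceed $\beta/2$. Discard these as well. What is left of $\mathrm{diag}(B)$ lies between $-\frac\beta2D$ and $\frac\beta2D$. ∎

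### 6.2 The Case of Termination

From now on, $T$, $A$ and $\mathcal Y$ refer to the final round. We will apply the following lemma twice.

**Lemma 6.3.** *Let $U\subseteq T$, and let $M\succeq0$ have rank at most $k$ and entries in $[-1,1]$. Suppose that*
$$\delta\ge\rho^2(\mu(U)+\varepsilon)\qquad\text{and}\qquad\|\mathrm{off}(\Sigma(T)-M-\Sigma(U))\|_K\le\delta.$$
*Then $\|\Sigma(U)\|_K=O(k^2\delta)$. Moreover, for every $u$ with $uu^T\preceq M$, some $y\in\mathcal Y$ has $\|u-y\|^2=O(k^2\delta)$.*

*Proof.* Write $E=\Sigma(U)$, $\Gamma=\|E\|_K$, $\theta=\theta(A)$ and $\zeta=\delta+\beta(\theta+\Gamma)$. The hidden constants below do not depend on $c_0$.

*Some choice of $\widetilde D$ gives $Z\approx M+E$.* The matrix $M-A$ has rank at most $3k$, and $\|\mathrm{off}(M-A)\|_{\rm sdp}=O(\theta+\Gamma+\delta)$. Apply Lemma 6.2 to it, and replace the exceptional blocks of $\mathrm{diag}(A)$ by the rounded blocks of $M$. This choice has $\|\widetilde D-\mathrm{diag}(M)\|_K=O(\zeta)$.

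Next, for $v\in K$,
$$\sum_l\langle v_l,x_l-r_l\rangle^2\le2\langle v^2,x+r\rangle\le4\rho+2\langle v^2,x-r\rangle.$$
Integrating over $U$ and using Cauchy–Schwarz gives
$$\|\mathrm{diag}(E)\|_K\le4\rho\mu(U)+2\sqrt{\mu(U)\Gamma}\le(4\rho+1/\beta)\mu(U)+\beta\Gamma=O(\zeta).$$
So $\mathrm{off}(\Sigma(T))+\widetilde D$ is within $O(\zeta)$ of the PSD matrix $M+E$. Therefore
$$\|Z-M-E\|_K=O(\zeta).\tag{3}$$

*The matrix $E$ is small.* No $v_i$ fails, so $E[v_i]\le\delta$ by Lemma 6.1. Since $E\succeq0$, we get $E[\sum_ic_iv_i]=O(k^2\delta)$ whenever $\|c\|_\infty\le2$.

Since $M$ has rank at most $k$, it annihilates some $v^*=\sum_ic_iv_i$ with $\|c\|_\infty=1$. This vector lies in $(k+1)K$. So (3) gives $\lambda\le Z[v^*]=O(k^2\zeta)$, with $\lambda$ as in Lemma 2.4.

Now take any $v\in K$. Then $v^\perp\in(2k+3)K$, so (3) and $M\succeq0$ give
$$E[v^\perp]\le4\lambda+O(k^2\zeta)=O(k^2\zeta).$$
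Together with the bound on $E[v-v^\perp]$, this shows that $\Gamma=O(k^2\zeta)$.

*The residual is small.* We have $\|Z-A'\|_K\le4\lambda$. Hence $\|A'-M\|_K=O(k^2\zeta)$ and $\theta(A')=O(k^2\zeta)$. Step 3 did not apply, so $\theta\le\varepsilon+2\theta(A')$. Thus
$$\theta+\Gamma\le O(k^2)\cdot\big(\delta+\beta(\theta+\Gamma)\big).$$
For small $c_0$, this gives $\theta+\Gamma=O(k^2\delta)$ and $\zeta=O(\delta)$, which proves the first claim.

Finally, if $uu^T\preceq M$, then every $v\in K$ satisfies
$$\langle v,u\rangle\le\sqrt{M[v]}\le\|Y^Tv\|_2+O(k\sqrt\delta).$$
By the minimax theorem, some $z$ with $\|z\|_2\le1$ has $\max_{v\in K}\langle v,u-Yz\rangle=O(k\sqrt\delta)$. Moving $z$ to the net costs at most $\xi\|A'\|_K^{1/2}=O(k\sqrt\delta)$. ∎

### 6.3 Distant Components Are Removed: Proof of Proposition 4.2

Let $U=T\setminus S_G$, $b=\mu(U)+\varepsilon$ and $M_G=\sum_{j\in G}w_j(p_j-r)(p_j-r)^T$. By independence and goodness, $\|\mathrm{off}(\Sigma(S_G)-M_G)\|_K\le\varepsilon$. Lemma 6.1 then gives
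$$\|\mathrm{off}(\Sigma(T\cap S_G)-M_G)\|_K=O(\rho^2\varepsilon).\tag{4}$$
So Lemma 6.3 applies to $U$ and $M_G$ with $\delta=O(\rho^2b)$. In particular,
$$\|\Sigma(U)\|_K=O(k^2\rho^2b).\tag{5}$$
Once we know that $b=O(k^6\varepsilon)$, all three parts of the proposition follow from this application and Lemma 6.1.

Suppose instead that $b>C_3k^6\varepsilon$ for a large constant $C_3$. We treat the surviving points of distant components as additional signal, and show that they make some $v_y$ fail.

Let $B_j=T\cap S_j$, $F=\{j\notin G:\mu(B_j)\ge\varepsilon\}$ and $U_0=U\setminus\bigcup_{j\in F}B_j$. Then $\mu(U_0)\le(k+1)\varepsilon$. Fix $j\in F$ and $v\in K$, and put $t_1=8\sqrt{\Delta_jL}$. Since $\rho\le2\Delta_j$, inequality (1) and goodness give
$$\int_{B_j}\langle v,x-p_j\rangle^2\le t_1^2\mu(B_j)+\int_{t_1}^{2d}4t\Big(e^{-t^2/(6\Delta_j+2t)}+\xi\Big)dt=O(\Delta_jL)\,\mu(B_j).\tag{6}$$
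Here the last integral is $O(\Delta_j\varepsilon)$, and is omitted if $t_1>2d$.

Let $\bar x_j$ be the mean of $B_j$. By (6), $\|\bar x_j-p_j\|=O(\sqrt{\Delta_jL})\le\Delta_j/2$. Hence $\mu(B_j)\Delta_j^2/4\le\|\Sigma(U)\|_K$. With (5) and $\mu(B_j)\le b$, this gives $\mu(B_j)\Delta_j=O(k\rho b)$. Centering at the mean only decreases the left side of (6), so
$$\|\Sigma(B_j)-\mu(B_j)(\bar x_j-r)(\bar x_j-r)^T\|_K=O(k\rho Lb).$$
By this and (4), Lemma 6.3 applies a second time, to the set $U_0$, with
$$M=M_G+\sum_{j\in F}\mu(B_j)(\bar x_j-r)(\bar x_j-r)^T,\qquad\delta=O(k\rho^2\varepsilon+k^2\rho Lb).$$
Some $j\in F$ has $\mu(B_j)\ge b/(2k)$. For this $j$, the lemma gives $y\in\mathcal Y$ with
$$\Big\|\bar x_j-r-\frac y{\sqrt{\mu(B_j)}}\Big\|^2=O\Big(\frac{k^4\rho^2\varepsilon}b+k^5\rho L\Big)=O\Big(\frac1{C_3}+\frac1{C_1}\Big)\frac{\rho^2}{k^2}\le\Big(\frac g4\Big)^2.$$
Thus $\langle v_y,\bar x_j-r\rangle\ge\|\bar x_j-r\|-g/2$. By (6) and Markov's inequality, at least half of the points $x\in B_j$ satisfy
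$$\langle v_y,x-r\rangle\ge\Delta_j-O(\sqrt{\Delta_jL})-\frac g2>\Delta_j\Big(1-\frac g{2\rho}\Big)-\frac g2\ge t_0.$$
The last step uses $\Delta_j\ge t_0+g$ and $t_0+g\le\rho$. These points have mass at least $\varepsilon/2>\varepsilon/t_0^3$. So $v_y$ fails, which contradicts termination. ∎

## 7 Fitting a Cluster, via Convex Programming

In this section we prove Proposition 4.3. For $j\in J$, consider the convex set
$$\mathcal C_j=\{p\in\mathcal B:\|\sqrt{w_j}(p-r)-y_j\|^2\le\gamma\}.$$
It contains $p_j$, and
$$w_j\|p-p'\|^2\le4\gamma\qquad\text{for all }p,p'\in\mathcal C_j.\tag{7}$$
Pick any $\bar p_j\in\mathcal C_j$, and let $Q_j=P_{\bar p_j}$.

For $c\in\mathbb R^J$, let $f_c=\sum_jc_jQ_j$, and define the seminorm $|c|_I=\|(f_c)_I\|_1$. The *profile* of a function $\psi$ is the vector $(\mathbb E_{Q_j}\psi)_{j\in J}$. Let $\mathcal P_I$ be the set of profiles of $[-1,1]$-valued functions of the coordinates in $I$. Then $|\cdot|_I$ is the support function of $\mathcal P_I$.

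Call $I$ *redundant* if $|c|_{[d]}\le2k\,|c|_{I^c}$ for all $c$.

### 7.1 Splitting the Coordinates

**Lemma 7.1.** *Partition $[d]$ into groups, and let $f$ be a signed combination of $k$ product distributions. Then $\|f\|_1\le\sum_{\mathcal S}2^{|\mathcal S|}\|f_{\mathcal S}\|_1$, where $\mathcal S$ ranges over sets of fewer than $k$ groups, and $f_{\mathcal S}$ is the marginal on their union.*

*Proof.* We use induction on $k$. The case $k=1$ is immediate. Order the groups, and write $f=\sum_jc_j\bigotimes_i\pi_{ji}$, where $\pi_{ji}$ is a distribution on group $i$. Telescoping gives
$$f=\Big(\sum_jc_j\Big)\bigotimes_i\pi_{ki}+\sum_i\pi_{k,<i}\otimes h_i,\qquad h_i=\sum_{j<k}c_j(\pi_{ji}-\pi_{ki})\otimes\pi_{j,>i}.$$
The first term has norm $\|f_\emptyset\|_1$.

For each fixed value of group $i$, the measure $h_i$ is a combination of $k-1$ products on the later groups. Apply the inductive hypothesis and sum over these values. This gives $\|h_i\|_1\le\sum_{\mathcal S}2^{|\mathcal S|}\|(h_i)_{\mathcal S\cup i}\|_1$, over sets $\mathcal S$ of fewer than $k-1$ later groups. Finally, $(h_i)_{\mathcal S\cup i}=f_{\mathcal S\cup i}-\pi_{ki}\otimes f_{\mathcal S}$ has norm at most $2\|f_{\mathcal S\cup i}\|_1$. ∎

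**Lemma 7.2.** *The set $[d]$ can be partitioned into $O(k^3)$ intervals, each of which is a singleton or is redundant.*

*Proof.* Let $m$ be a large constant times $k^3$. We first show that among any $m$ disjoint intervals, one is redundant.

Use these intervals and the set of remaining coordinates as groups, and let $\kappa=(2m+3)^k$. By Lemma 7.1 and duality, $\mathcal P_{[d]}$ lies in $\kappa$ times the convex hull of the sets $\mathcal P_{\mathcal S}$ with $|\mathcal S|<k$.

Work in the span of $\mathcal P_{[d]}$, and let $\mathrm{vol}(I)$ be the largest absolute determinant of a square matrix with columns in $\mathcal P_I$. The determinant is multilinear. So some union $I_0$ of at most $k^2$ groups has $\mathrm{vol}(I_0)\ge\kappa^{-k}\,\mathrm{vol}([d])>0$.

Add the other intervals to $I_0$ one at a time. Since $2^{m-k^2}>\kappa^k$, at some step we add an interval $I$ to a set $I_1$ and have $\mathrm{vol}(I_1\cup I)\le2\,\mathrm{vol}(I_1)$. By Cramer's rule, each member of $\mathcal P_{I_1\cup I}$ is a combination of at most $k$ members of $\mathcal P_{I_1}$, with coefficients in $[-2,2]$. Hence $|c|_{I_1\cup I}\le2k|c|_{I_1}$ for all $c$.

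Let $I_2$ be the complement of $I_1\cup I$. For each value $z$ of the coordinates in $I_2$, apply the last inequality to the vector $(c_j\,(Q_j)_{I_2}(z))_j$, and sum over $z$. This gives $|c|_{[d]}\le2k|c|_{I_1\cup I_2}$, so $I$ is redundant.

Now scan $[d]$ from the left, and repeatedly cut off the shortest non-redundant prefix of what remains. There are fewer than $m$ cuts. Each piece is a redundant interval, possibly empty, followed by a singleton. The final remainder is redundant. ∎

### 7.2 Bounding the Linear Term

Let $\nu_I(c)=|c|_{I^c}+\varepsilon\|c\|_1$, which is a norm. The next lemma says that any first-order change of the parameters on $I$ is detected by a linear function on $I$ times a bounded function outside $I$.

**Lemma 7.3.** *Let $I$ be a singleton or redundant. Let the vectors $u_j$ be supported on $I$, with rows summing to zero. Then*
$$\Big\|\sum_j\partial_{u_j}Q_j\Big\|_1\le25k^4\max_{v\in K}\nu_I\big((\langle v,u_j\rangle)_j\big).$$

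*Proof.* Fix a function $\varphi$ with values in $[-1,1]$. Let $\mathbf e_a$ denote the point mass at symbol $a$. Define $h(c)\in\mathbb R^{d\times q}$, linearly in $c$, by
$$h(c)_{la}=\int\varphi\ d\big((\mathbf e_a-r_l)\otimes(f_c)_{-l}\big)\quad\text{for }l\in I,$$
with all other rows zero. We claim that
$$\nu_I(c)\le1\quad\Longrightarrow\quad h(c)\in25k^3K.\tag{8}$$

Assume this for now. Fact 2.5, applied to the unit ball of $\nu_I$, gives a basis $c^i$ in that ball whose coordinate functionals satisfy $|\lambda^i(c)|\le\nu_I(c)$. Since $(u_j)_l=\sum_a(u_j)_{la}(\mathbf e_a-r_l)$, expanding in this basis gives
$$\int\varphi\ d\Big(\sum_j\partial_{u_j}Q_j\Big)=\sum_i\lambda^i\big((\langle h(c^i),u_j\rangle)_j\big).$$
The lemma follows from (8) by maximizing over $\varphi$.

It remains to prove (8). Write $h=h(c)$ and $f=f_c$. If $I$ is a singleton, then $h$ has one nonzero row, with entries bounded by $2$, so $h\in2K$.

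Suppose now that $I$ is redundant. Then $\|f\|_1\le2k$ and $\|h\|_\infty\le4k$. For $v\in K$, inequality (1) gives $\mathbb E_{Q_j}(|\langle v,X-r\rangle|-2\rho)_+\le24e^{-\rho/6}\le\varepsilon$. Hence $\int|\langle v,x-r\rangle|\,d|f|\le4k\rho+\varepsilon\|c\|_1\le5k\rho$. In other words,
$$\Big\|\int\psi(x)(x-r)\,df\Big\|\le5k\rho\qquad\text{whenever }|\psi|\le1.\tag{9}$$

For $l\in I$, let $c^{la}_j=c_j(\bar p_j-r)_{la}$, $f^{la}=(f_{c^{la}})_{-l}$ and $n_{la}=\|f^{la}\|_1$. Set the other rows of $n$ to zero. Let $\psi_i$ be at most $k$ functions whose profiles form the basis that Fact 2.5 gives for $\mathcal P_{I^c}$. By redundancy, and then by independence under each $Q_j$,
$$n_{la}\le2k\,|c^{la}|_{I^c}\le2k\sum_i\Big|\int\psi_i(x)(x_{la}-r_{la})\,df\Big|.$$
So (9) gives $\|n\|\le10k^3\rho$.

We have $x_{la}f=\mathbf e_a\otimes(r_{la}f_{-l}+f^{la})$, and these measures sum over $a$ to $f$. Therefore
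$$(x_{la}-r_{la})f=r_{la}(\mathbf e_a-r_l)\otimes f_{-l}+\mathbf e_a\otimes f^{la}-r_{la}\sum_b\mathbf e_b\otimes f^{lb}.$$
Integrating $\varphi$ against both sides yields
$$r_{la}|h_{la}|\le\Big|\int\varphi(x)(x_{la}-r_{la})\,df\Big|+n_{la}+r_{la}\sum_bn_{lb}.$$
The vector formed by the last term has norm at most $\|n\|$. Indeed, for $v\in K$, the vector with entries $v'_{lb}=\sum_ar_{la}|v_{la}|$ lies in $K$ by Jensen's inequality. With (9), we conclude that $\|r\circ h\|\le25k^3\rho$.

The least $t$ with $h\in tK$ is $t=\max\big(\|h\|_\infty,\sqrt{\langle h^2,r\rangle/\rho}\big)$. Since $\|h\|_\infty\le4k$ and $\langle h^2,r\rangle=\langle h,r\circ h\rangle\le25k^3\rho\,t$, we get $t\le25k^3$. ∎

### 7.3 The Convex Program: Proof of Proposition 4.3

For an interval $I$, let $\Psi_I$ consist of the functions $\mathrm{sign}((f_c)_{I^c})$ for $c\in([-1,1]\cap\xi\mathbb Z)^J$, where $\mathrm{sign}(0)=-1$. Rounding $c/\|c\|_1$ to this grid shows that
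$$|c|_{I^c}\le\max_{\psi\in\Psi_I}\int\psi\,df_c+\varepsilon\|c\|_1.$$
By Fact 2.5, there are $\psi_{I1},\dots,\psi_{Ik}\in\Psi_I$ such that, for all $c$,
$$\nu_I(c)\le\sum_i\Big|\sum_jc_j\,\mathbb E_{Q_j}\psi_{Ii}\Big|+2\varepsilon\|c\|_1.\tag{10}$$

> **Algorithm 4: Fit**
>
> 1. Compute $\bar p_j\in\mathcal C_j$ for $j\in J$.
> 2. Guess the partition of Lemma 7.2 and the functions $\psi_{Ii}$.
> 3. Guess numbers $z_{Iij}\in[-1,1]\cap\xi\mathbb Z$ within $\xi$ of $\mathbb E_{P_j}\psi_{Ii}$.
> 4. Return points $p_j'\in\mathcal C_j$ such that, for all $I$ and $i$,
> $$\Big\|\sum_jw_jz_{Iij}(p_j'-r)_I-\int_T\psi_{Ii}(x)(x-r)_I\Big\|\le2\gamma.$$

Step 4 is a convex feasibility problem. Suppose that the guesses are right.

*The true parameters are feasible.* By Cauchy–Schwarz, replacing $T$ by $S_J$ changes the integral by at most $\gamma$ in norm. The function $\psi_{Ii}$ does not depend on the coordinates in $I$. So by goodness, the integral over $S_J$ differs from $\sum_jw_jz_{Iij}(p_j-r)_I$ by $O(k\xi)$ in each entry, which is less than $\gamma$ in norm.

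*Every feasible point is accurate.* Let $u_j=w_j(p_j'-p_j)$. Since both $(p_j)$ and $(p'_j)$ are feasible, $\|\sum_jz_{Iij}(u_j)_I\|\le4\gamma$. By Lemma 2.2 and (7),
$$|z_{Iij}-\mathbb E_{Q_j}\psi_{Ii}|\cdot\|u_j\|\le\big(4\|p_j-\bar p_j\|+\xi\big)\,w_j\|p_j'-p_j\|=O(\gamma).$$
Hence $\|\sum_j\mathbb E_{Q_j}[\psi_{Ii}]\,(u_j)_I\|=O(k\gamma)$.

For $v\in K$, the vector $c=(\langle v,(u_j)_I\rangle)_j$ has $\|c\|_1\le2\rho$. So (10) gives $\nu_I(c)=O(k^2\gamma)$. Applying Lemma 7.3 on each of the $O(k^3)$ intervals gives $\|\sum_j\partial_{u_j}Q_j\|_1=O(k^9\gamma)$.

Finally, expand both $P_{p_j'}$ and $P_j$ around $Q_j$. By Lemma 2.2 and (7),
$$\|w_j(P_{p_j'}-P_j)-\partial_{u_j}Q_j\|_1=O(\gamma).$$
Summing over $j$ completes the proof. ∎

## 8 Hardness of Smaller Error, via Sparse LPN

In this section we prove Theorem 1.4. Take $m$ from Assumption 1.3 for the exponent $C+2$. Let $p$ be a prime between $L/(40\ln L)$ and $L/(20\ln L)$, so that $(2p)^{10p}\le1/\varepsilon$. Let $\sigma=(c_m\varepsilon)^{1/k}$, where $c_m>0$ is small and depends only on $m$. These quantities are constants as $n\to\infty$.

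### 8.1 The Hard Instance

The $d=np$ coordinates are *items* $(l,z)\in[n]\times\mathbb F_p$. Given a secret $s\in\mathbb F_p^n$, the *value* of the item $(l,z)$ is $z-s_l$. Let $\pi_0$ be uniform on $\mathbb F_p$, and let $\pi_u=(1-u)\pi_0+u\,\mathbf e_0$.

Define $\Pi_{s,u}$ as follows. Draw $t\sim\mathrm{Poisson}(p)$ independent items, each with a uniform index $l$ and a value drawn from $\pi_u$. Output the indicator vector of the set of items drawn. The counts of different items are independent, so $\Pi_{s,u}$ is a binary product distribution. The distribution $\Pi_0=\Pi_{s,0}$ does not depend on $s$.

Let $u=\sigma$ if $k=1$, and let $u$ be uniform in $\{\pm\sigma\}$ if $k=2$. Then $\Pi_s=\mathbb E_u\Pi_{s,u}$ is a mixture of $k$ products. Under $\Pi_{s,u}$, the probability that no item has value $0$ is $e^{-1-(p-1)u}$. Hence
$$d_{\rm TV}(\Pi_s,\Pi_0)=\Omega\big((p\sigma)^k\big)=\Omega\big(c_m\,\varepsilon(L/\ln L)^k\big).\tag{11}$$

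We now cancel the low-order information about $s$. By Lagrange interpolation, there are $\beta_0,\dots,\beta_{m^2}$ such that
$$\mathbb E_uh(u)-h(0)=\sum_i\beta_i\,h(i/m^2)$$
for all polynomials $h$ of degree at most $m^2$. Taking $h$ to be the Lagrange basis polynomials shows that $\sum_i|\beta_i|=O_m(\sigma^k)$. For $k=2$, this uses $\mathbb Eu=0$. Define a signed measure on $\mathbb F_p^t$ by
$$G_t=\mathbb E_u\pi_u^{\otimes t}-\sum_i\beta_i\,\pi_{i/m^2}^{\otimes t}.$$
Its Fourier coefficient at a vector $a$ of Hamming weight $j$ is $g_j=\mathbb Eu^j-\sum_i\beta_i(i/m^2)^j$. Thus $g_0=1$, $g_j=0$ for $1\le j\le m^2$, and $|g_j|\le\varepsilon$ for $j>m^2$. By Fourier inversion,
$$p^tG_t(y)=1+\sum_{|a|>m^2}g_{|a|}\cos(2\pi\langle a,y\rangle/p).\tag{12}$$
For $t\le10p$, this is nonnegative, so $G_t$ is a probability distribution.

Let $R_s$ be defined like $\Pi_s$, except that the $t$ values are drawn from $G_t$ when $t\le10p$, and uniformly otherwise.

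**Lemma 8.1.** *$d_{\rm TV}(R_s,\Pi_s)\le\varepsilon/40$.*

*Proof.* Expanding in powers of $u$ gives $\|\mathbb E_u\pi_u^{\otimes t}-\pi_0^{\otimes t}\|_1\le\sum_{j\ge k}\binom tj(2\sigma)^j\le3^t\sigma^k$. So the distance is at most
$$\sum_i|\beta_i|+\sigma^k\sum_{t>10p}\frac{(3p)^t}{t!}=O_m(\sigma^k).\qquad∎$$

### 8.2 The Reduction

**Lemma 8.2.** *There is a sampler that takes a field element $s^*$ and sparse LPN equations in variables $s_0,\dots,s_n$, and uses $O(n)$ equations per sample in expectation. If the equations are planted and $s^*=s_0$, its output law is $o(1)$-close to $R_s$. If their right-hand sides are uniform, its output law is $o(1)$-close to $\Pi_0$.*

*Proof.* We first obtain equations with prescribed coefficients on random variables from $[n]$. Order the variables of each input equation at random. For $m$ prescribed nonzero coefficients, wait for an equation that matches them and avoids $s_0$. For $m-1$ prescribed coefficients, wait for a matching equation that also contains $s_0$, and substitute $s^*$ for $s_0$. Each wait uses $O(n)$ equations in expectation.

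Every integer above $m^2$ is a sum of copies of $m$ and $m-1$. So for any $a\in\mathbb F_p^t$ with $|a|>m^2$, we can add $h\le t$ such equations to get
$$b=\sum_ia_is_{l_i}+e.$$
Where $a_i=0$, we choose $l_i$ uniformly. The tuple $(l_1,\dots,l_t)$ is $O(1/n)$-close to uniform. The noise $e$ is zero with probability $2^{-h}$ and uniform otherwise.

The sampler draws $t\sim\mathrm{Poisson}(p)$. If $t>10p$, it uses $t$ uniform items. Otherwise it repeats the following trial until it accepts, and then uses the items $(l_i,z_i)$.

1. Draw uniform $a,z\in\mathbb F_p^t$.
2. If $|a|\le m^2$, draw uniform indices $l_i$, and accept with probability $1/2$.
3. Otherwise obtain $l_1,\dots,l_t$ and $b$ as above, and accept with probability
$$\tfrac12+\tfrac12\,p^t2^hg_{|a|}\cos\big(2\pi(\langle a,z\rangle-b)/p\big).$$

This is a valid probability, because $(2p)^t\varepsilon\le1$.

Treat the indices as exactly uniform, at a cost of $o(1)$ in total variation. In the planted case, $\langle a,z\rangle-b=\langle a,y\rangle-e$, where $y$ is the vector of values. Average over $e$ and $a$, and use (12). The items are accepted with probability $\frac12p^tG_t(y)$, so the accepted values have law $G_t$. When $b$ is uniform, all items are accepted with probability $1/2$, so they remain uniform. ∎

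*Proof of Theorem 1.4.* Suppose a learner achieves error $\delta=c\,\varepsilon(L/\ln L)^k$. For small $c$, (11) gives $d_{\rm TV}(\Pi_s,\Pi_0)\ge5\delta$.

Independent samples from a distribution within $\varepsilon/20$ of a target can be coupled with samples from the target. By Markov's inequality, at most an $\varepsilon$-fraction of them differ, with probability at least $0.95$. So the learner succeeds on such samples with probability more than $0.6$.

For each $s^*\in\mathbb F_p$, run the learner $O(\log p)$ times on fresh samples from Lemma 8.2. For each output $\widehat P$, estimate
$$d_{\rm TV}(\widehat P,\Pi_0)=\mathbb E_{X\sim\Pi_0}\big(1-\widehat P(X)/\Pi_0(X)\big)_+$$
to within $\delta$ by sampling. Answer "planted" if, for some $s^*$, most of the estimates exceed $2.5\delta$.

In the planted case with $s^*=s_0$, Lemmas 8.1 and 8.2 show that the samples come from a distribution within $\varepsilon/20$ of $\Pi_s$. A successful run then ends at distance at least $4\delta$ from $\Pi_0$. In the uniform case, for every $s^*$, a successful run ends within $\delta$ of $\Pi_0$. So the answer is correct with probability at least $0.9$ in both cases.

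The expected number of equations used is $O(n^{C+1})$, so $n^{C+2}$ equations suffice with probability $1-o(1)$. This contradicts Assumption 1.3. ∎

## A Deferred Proofs from Section 2

*Proof of Lemma 2.2.* We first show that $K(p,1)\subseteq2K$ for $p\in\mathcal B$. Let $v\in K(p,1)$ and $s=\langle v^2,r\rangle$. If $s>\rho$, then $\sqrt{\rho/s}\,v^2\in K$. Hence
$$s=\langle v^2,p\rangle+\langle v^2,r-p\rangle\le1+\sqrt{s\rho}\le2\sqrt{s\rho},$$
so $s\le4\rho$. It follows that $\|u\|_{p,1}\le2\|u\|$.

The set $K(p,1)$ is the intersection of a cube and a possibly degenerate ellipsoid. By duality, we can write $u=a+b$ with
$$\|a\|_1+\Big(\sum_ib_i^2/p_i\Big)^{1/2}=\|u\|_{p,1},$$
where $b$ vanishes wherever $p$ does. From each row of $a$ and of $b$, subtract its sum times $p_l$. This preserves $a+b=u$ and makes all rows sum to zero. It at most doubles $\alpha:=\|a\|_1$, and it does not increase $\omega:=(\sum_ib_i^2/p_i)^{1/2}$. So now $\alpha+\omega\le4\|u\|$.

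For every signed measure $f$, we have $\|\partial_af\|_1\le\alpha\|f\|_1$. Let $Y_l$ be the ratio of $b_l$ to $p_l$ at the symbol in coordinate $l$. Under $P_p$, these variables are independent and centered, with total variance $\omega^2$. The measures $\partial_bP_p$ and $\partial_b^2P_p$ have densities $\sum_lY_l$ and $\sum_{l\ne l'}Y_lY_{l'}$ with respect to $P_p$. By Cauchy–Schwarz, their norms are at most $\omega$ and $\sqrt2\,\omega^2$. Since $\partial_a$ and $\partial_b$ commute,
$$\|\partial_uP_p\|_1\le4\|u\|,\qquad\|\partial_u^2P_p\|_1\le2(\alpha+\omega)^2\le32\|u\|^2.$$
These bounds hold at every point of the convex set $\mathcal B$. Taylor's theorem on the segment from $p$ to $p'$ gives the lemma. ∎

*Proof of Lemma 2.3.* (a) The first inequality follows by taking $X=vv^T$. For any feasible $X$, all vectors $(\pm\sqrt{X_{ii}})_i$ lie in $K$. Grothendieck's inequality, whose constant is less than $2$ (see [AN06]), gives $|\langle A,X\rangle|\le2\max_{u,v\in K}|u^TAv|$. By polarization, this is at most $4\|A\|_K$.

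(b) By semidefinite duality, for each sign there are a vector $a\ge0$ and a number $b\ge0$ such that $\pm A\preceq\mathrm{Diag}(a+br)$ and $\sum_ia_i+bs<\theta$. We may increase $a$ slightly to make it positive. This diagonal matrix has $\|\cdot\|_K$-norm at most $\theta$. Let $D$ be the sum of the two matrices.

(c) We use Nesterov's rounding [Nes98]. Take an optimal $X$, draw $z\sim\mathcal N(0,X)$, and set $v_i=\sqrt{X_{ii}}\,\mathrm{sign}(z_i)$. Then $v\in K$ and $\mathbb E\,vv^T\succeq\frac2\pi X$. Since $A[v]\le\|A\|_{\rm sdp}$ always, we have $A[v]\ge\|A\|_{\rm sdp}/2$ with constant probability. ∎

*Proof of Lemma 2.4.* Start from $k+1$ standard basis vectors, which lie in $K$. Let $Z_i[v]$ be the squared $Z$-distance from $v$ to the span of $\{v_{i'}:i'\ne i\}$. This is a PSD quadratic form. Whenever Lemma 2.3(c) finds $v\in K$ with $Z_i[v]>2Z_i[v_i]$, replace $v_i$ by $v$.

Each replacement at least doubles the Gram determinant, which stays between $\xi^{k+1}$ and $\|Z\|_K^{k+1}$. So there are $O(k\log(\|Z\|_K/\xi))$ replacements. At the end, every $v\in K$ and every $i$ satisfy
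$$c_i^2Z_i[v_i]+Z[v^\perp]=Z_i[v]\le4Z_i[v_i].$$
This gives $|c_i|\le2$ and $Z[v^\perp]\le4\lambda$. ∎
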